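\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite,indentfirst}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\mo}{\overline m}
\newcommand{\ml}{\underline m}

\title{Stable Finite-Time Blowup of Spherically Symmetric Classical Solutions to the Three-Dimensional Isothermal Compressible Navier--Stokes System with Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that classical solutions of the three-dimensional Navier--Stokes system for an isothermal ideal gas with constant viscosities blow up in finite time whenever their spherically symmetric initial data satisfy a few inequalities. The density is positive at infinity and vanishes either on a ball or at a single point. At the blowup time the density becomes infinite at the origin. For a vacuum ball with a monotone edge, the ball collapses at that time and the velocity becomes infinite too. The known implosion theorems choose the data on a set of finite codimension near a self-similar Euler profile. The blowup obtained here persists under all small symmetric perturbations of the initial acceleration and of the logarithm of the density. The proof uses no profile, spectral theory or computer assistance. It rests on maximum principles for the effective viscous flux.
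\end{abstract}

\section{Introduction}

A viscous, heat-conducting, ideal polytropic gas with density $\rho$, velocity $u$ and temperature $\theta$ obeys
\begin{equation}\label{full}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
\rho\dot u+R\na(\rho\theta)=\mu\Delta u+(\mu+\lambda)\na\div u,\\
R\rho\dot\theta=(\gamma-1)\left(\kappa\Delta\theta-R\rho\theta\div u+\lambda(\div u)^2+2\mu|\mathfrak D(u)|^2\right).
\end{cases}
\end{equation}
Here $\dot f=f_t+u\cdot\na f$, $\mathfrak D(u)$ is the symmetric part of $\na u$, and the constant viscosities satisfy $\mu>0$, $2\mu+3\lambda\ge0$. This paper concerns the isothermal member of the family, in which $\gamma=1$ and $\theta$ is a positive constant. With the sound speed $c=\sqrt{R\theta}$, the system becomes
\begin{equation}\label{iso}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
\rho\dot u+c^2\na\rho=\mu\Delta u+(\mu+\lambda)\na\div u.
\end{cases}
\end{equation}
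We pose it in $\R^3$, with
\begin{equation}\label{data}
(\rho,u)|_{t=0}=(\rho_0,u_0),\qquad (\rho,u)\to(\tilde\rho,0)\ \text{ as }|x|\to\infty,\qquad \tilde\rho>0.
\end{equation}

In one dimension, large smooth solutions with positive density are global \cite{KS}. In three dimensions, Matsumura--Nishida \cite{MN} treated small smooth perturbations of a constant state, and Hoff \cite{H95,H97} treated discontinuous ones. Huang--Li--Xin \cite{HLX} for isentropic flows, and Huang--Li \cite{HL} for \eqref{full}, showed that classical solutions remain global in the presence of vacuum and large oscillations if the initial energy is small. For large data there are the weak solutions of Lions \cite{L} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP}. In spherical symmetry there are also those of Hoff \cite{H92} for \eqref{iso} and of Jiang--Zhang \cite{JZ} for isentropic flows. These results do not say what happens to a classical solution when its energy is large.

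Two kinds of blowup theorems bear on this question. The first kind starts with Xin \cite{X} and uses a virial identity. It applies to large classes of data but does not describe the singularity. Moreover, for compactly supported densities the Sobolev class used in \cite{X} may contain no solution even for a short time \cite{LWX}. The theorem of Xin--Yan \cite{XY} avoids this class, but it needs the temperature equation without heat conduction. Shao--Wang--Wei--Zhang \cite[Problem 1]{SWWZ} therefore asked for a virial-type proof of blowup for barotropic flows, in a class where the Cauchy problem is locally well posed.

The second kind is the implosion of Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}. They perturbed smooth self-similar Euler solutions and obtained isentropic Navier--Stokes blowup for $1<\gamma<1+2/\sqrt3$, outside a countable set. Later works reached $\gamma=7/5$ \cite{BCG}, $\gamma=5/3$ \cite{SWWZ}, non-radial data \cite{CGSS} and, very recently, the heat-conducting system \cite{GH}. In all of them the data are selected on a set of finite codimension to suppress unstable modes, and computations indicate that such modes are present \cite{B}. Thus these theorems leave open whether the density of a viscous gas can blow up without fine tuning of the data, even in spherical symmetry.

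We show that it can, for \eqref{iso}, in the class of classical solutions with interior vacuum and positive far-field density that is considered in \cite{HLX,HL}.

We use the standard spaces $L^p$, $H^k$ and $D^k$ on $\R^3$, and we put $\nu\triangleq2\mu+\lambda$. The data will always satisfy
\begin{equation}\label{reg}
\rho_0\ge0,\qquad \rho_0-\tilde\rho\in H^3,\qquad u_0\in H^3,
\end{equation}
and the compatibility condition
\begin{equation}\label{comp}
-\mu\Delta u_0-(\mu+\lambda)\na\div u_0+c^2\na\rho_0=\rho_0g,\qquad g\in H^1.
\end{equation}
Thus $-g$ is the initial acceleration. Such data generate a unique classical solution on a maximal interval $[0,T^*)$; see Lemma \ref{local}. For spherically symmetric data we write
\[
\mathcal M(r)\triangleq\int_0^r\rho_0(s)s^2ds .
\]

\begin{theorem}\label{th}
There is an absolute constant $K$ with the following property. Let $(\rho_0,u_0,g)$ be spherically symmetric and satisfy \eqref{reg} and \eqref{comp}, and let the set $\{\rho_0=0\}$ be the origin or a closed ball. Denote by $r_0$ the smallest positive root of $c\mathcal M(r)=K\nu r^2$. Suppose that, for $|x|\le r_0$,
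\begin{equation}\label{in}
|x|^3\rho_0\ge K\mathcal M(|x|),\qquad -u_0\cdot x\ge \frac{Kc}{r_0}|x|^2,\qquad g\cdot x\ge0,
\end{equation}
and that
\begin{equation}\label{out}
\nu\div u_0<c^2\rho_0\ \text{ in }\R^3,\qquad \int_{|x|<r}\frac{\rho_0u_0\cdot x}{|x|^3}dx\le0\ \text{ for all }r>0 .
\end{equation}
Then the classical solution of \eqref{iso}, \eqref{data} has the finite life span
\begin{equation}\label{life}
T^*\le \frac{r_0}{Kc}.
\end{equation}
There is a decreasing function $a(t)$ with $0<a(t)\le C(T^*-t)^{1/2}$ such that
\begin{equation}\label{blow}
\rho(x,t)\ge\frac{\nu}{c\,a(t)}\qquad\text{for }|x|=a(t),\quad 0\le t<T^*,
\end{equation}
and the vacuum set at time $t$ lies in $\{|x|<a(t)\}$. If, in addition,
\begin{equation}\label{edge}
r^3\rho_0(r)/\mathcal M(r)\to\infty\qquad\text{as }\mathcal M(r)\to0^+,
\end{equation}
then $|u(x,t)|\to\infty$ on the sphere $|x|=a(t)$ as $t\to T^*$.
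\end{theorem}

Condition \eqref{comp} determines $u_0$ from $\rho_0$ and $g$, so $(\rho_0,g)$ are the free data of the problem with vacuum. In these variables the blowup is stable.

\begin{cor}\label{cor}
For every $\varepsilon>0$ there are spherically symmetric data with $\rho_0-\tilde\rho,\ g\in C_c^\infty$ and
\[
\int\left(\tfrac12\rho_0|u_0|^2+c^2\big(\rho_0\log(\rho_0/\tilde\rho)-\rho_0+\tilde\rho\big)\right)dx+\|u_0\|_{H^1}\le\varepsilon
\]
that have the following property. For any ball $B$, Theorem \ref{th} applies to all the data generated by $((1+\psi)\rho_0,\,g+\hat g)$, where $\psi,\hat g\in C_c^\infty(B)$ are spherically symmetric and sufficiently small in $C^1$. One can take $\rho_0$ to vanish only at the origin. One can also take it to vanish on a ball and to satisfy \eqref{edge}.
\end{cor}

\begin{remark}
The three conditions in \eqref{in} say that near the center the gas is hollow, converges supersonically at $|x|=r_0$, and is not being decelerated. Hollow means that the density on each sphere is much larger than its average inside that sphere. Outside the ball $|x|\le r_0$, the data may be arbitrarily large and oscillatory, subject only to the sign conditions \eqref{out}. Condition \eqref{edge} holds for every vacuum ball near whose boundary $\rho_0$ is nondecreasing.
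\end{remark}

\begin{remark}
The bound \eqref{life} comes from the concavity in time of the mean radius of an inner portion of the gas. In this sense Theorem \ref{th} answers the three-dimensional case of \cite[Problem 1]{SWWZ} at the endpoint $\gamma=1$. For a vacuum ball it is a viscous counterpart of the cavity collapse studied by Rayleigh \cite{R} and Hunter \cite{Hu}.
\end{remark}

\begin{remark}
In \cite{HLX,HL} the energy threshold for global existence depends on the upper bound of the initial density. Corollary \ref{cor} shows that any such theorem for \eqref{iso} must have this dependence, even when $u_0$ is small in $H^1$.
\end{remark}

\begin{remark}
We do not prove the corresponding statement for $\gamma>1$, with or without heat conduction. A variable temperature adds the term $R\rho\dot\theta$, which has no sign, to the equation of the effective viscous flux. We also make no claim about perturbations that break the symmetry or fill the vacuum.
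\end{remark}

Let us describe the proof, in units where $c=\nu=1$. Let $m=\int_0^r\rho s^2ds$ be the mass coordinate, and let $a(t)$ be the radius at which $m=r^2$. Near this radius pressure, viscosity and inertia are comparable, so viscosity is not a perturbation. We show that the gas at this radius keeps a large inward speed until $a(t)$ reaches zero.

The first step is to prove that no inner portion of the gas is ever decelerated. The quantity $F=\int_0^m r\dot w\,dm$, where $w$ is the inward speed, solves a parabolic equation. Its source is positive at the zeros of $F$ as long as the flow is hollow and supersonic. The difficulty is that this region shrinks to a point, and we have no upper bounds for the gas it leaves behind. We get around this with three one-sided estimates that hold in the whole space, each of which supplies the sign needed for the next (Lemmas \ref{lJ}--\ref{lS}). A barrier that is singular at the edge of the region then gives $F\ge0$ (Lemma \ref{lF}).

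This is not yet enough. The sphere $r=a(t)$ moves through the gas towards particles that are closer to the center and may be slower. The second step shows that the pressure makes up for this loss. A thin layer that is not being compressed from behind has to expand, and so its inner part overtakes its mean speed by a fixed amount (Lemma \ref{gain}). This gain is repeated on infinitely many scales.

Section 2 contains the local theory and the basic identities. Sections 3 and 4 carry out the two steps above. Theorem \ref{th} and Corollary \ref{cor} are proved in Section 5.

\section{Preliminaries}

We use the following local existence theorem of Cho--Kim.

\begin{lemma}[\cite{CK}]\label{local}
Under \eqref{reg} and \eqref{comp}, the problem \eqref{iso}, \eqref{data} has a unique solution on a maximal interval $[0,T^*)$ such that, for $0<\tau<T<T^*$,
\[
\begin{gathered}
\rho-\tilde\rho\in C([0,T];H^3),\qquad u\in C([0,T];D^1\cap D^3)\cap L^2(0,T;D^4)\cap L^\infty(\tau,T;D^4),\\
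u_t\in L^\infty(0,T;D^1)\cap L^2(0,T;D^2),\qquad \sqrt\rho\,u_t\in L^\infty(0,T;L^2),\\
u_t\in L^\infty(\tau,T;D^3),\qquad u_{tt}\in L^\infty(\tau,T;D^1\cap D^2).
\end{gathered}
\]
\end{lemma}

In particular, $\rho$, $\na\rho$, $u$ and $\na u$ are continuous up to $t=0$, while $\na^2u$ and $\na u_t$ are continuous for $t>0$. Also $(\rho,\na u)\to(\tilde\rho,0)$ at infinity, uniformly on $[0,T]$.

By uniqueness, spherical symmetry is preserved, and then the viscous force equals $\nu\na\div u$. Replacing $(t,u,\rho)$ by $(ct,u/c,c\rho/\nu)$, we assume from now on that $c=\nu=1$. With
\[
\si\triangleq\rho-\div u,
\]
which is the effective viscous flux up to a sign and a constant, the momentum equation reads $\rho\dot u=-\na\si$. Hence $\na^2\si$ and $\si_t$ are continuous for $t>0$. The energy identity gives
\begin{equation}\label{energy}
\sup_{t<T^*}\int\left(\rho|u|^2+\rho\log(\rho/\tilde\rho)-\rho+\tilde\rho\right)dx+\int_0^{T^*}\|\na u\|_{L^2}^2dt\le C .
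\end{equation}

The next lemma is a case of the Serrin-type criterion of \cite{HLXs}. We recall the argument, since our pressure law is linear. The lemma is not needed for \eqref{life}.

\begin{lemma}\label{crit}
For a spherically symmetric solution with $T^*<\infty$,
\[
\sup_{t<T^*}\|\rho\|_{L^\infty}+\int_0^{T^*}\|u\|^2_{L^\infty}dt=\infty .
\]
\end{lemma}

\begin{proof}
Suppose not, and put $G=\si-\tilde\rho$. Since $u$ is a gradient, \eqref{energy} gives $\|\na u\|_{L^p}\le C(1+\|G\|_{L^p})$ for $2\le p\le6$. From $G_t=-\div(\rho u+u_t)$ and $\na G=-\rho\dot u$ we get
\[
\frac{d}{dt}\|G\|_{L^2}^2+\int\rho|\dot u|^2dx\le C+C\|u\|_{L^\infty}^2\|\na u\|_{L^2}^2 .
\]
So $\na u\in L^\infty_tL^2_x$ and $\sqrt\rho\,\dot u\in L^2_{t,x}$ up to $T^*$. Next, following Hoff \cite{H95}, take the material derivative of the momentum equation and test it with $\dot u$. As $\dot\si=-\div\dot u+|\na u|^2-\rho\div u$, this yields
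\[
\frac d{dt}\int\rho|\dot u|^2dx+\|\na\dot u\|_{L^2}^2\le C\left(1+\|\na u\|_{L^4}^4+\|\sqrt\rho\,\dot u\|_{L^2}^2\right)\le C\left(1+\|\sqrt\rho\,\dot u\|_{L^2}^3\right).
\]
By Gronwall's inequality, $\sqrt\rho\,\dot u\in L^\infty_tL^2_x$ and $\na\dot u\in L^2_{t,x}$. Therefore $\na G\in L^2_t(L^2\cap L^6)$ and $\div u\in L^2_tL^\infty_x$. For radial fields $\|\na u\|_{L^\infty}\le C\|\div u\|_{L^\infty}$, so the continuity equation gives $\na\rho\in L_t^\infty(L^2\cap L^6)$. Given these bounds, the higher-order estimates of \cite{HLX} control $\|\rho-\tilde\rho\|_{H^3}$, $\|\na u\|_{H^2}$ and $\|\na\dot u\|_{L^2}$ up to $T^*$. The local theory then continues the solution beyond $T^*$, a contradiction.
\end{proof}

Write $u=-w\,x/r$ with $r=|x|$, so that $w$ is the inward speed, and let $m=\int_0^r\rho s^2ds$. The vacuum set is carried by the flow. Under the hypotheses of Theorem \ref{th}, $m\in(0,\infty)$ is therefore a Lagrangian coordinate on $\{\rho>0\}$. \emph{From now on all functions are functions of $(m,t)$, and $\partial_t$ is taken at fixed $m$.} The system becomes
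\begin{equation}\label{lag}
r_t=-w,\quad r_m=\frac1{\rho r^2},\quad(\log\rho)_t=\si-\rho,\quad w_t=r^2\si_m,\quad (r^2w)_m=\frac\si\rho-1 .
\end{equation}
We define
\[
b\triangleq\frac wr,\qquad q\triangleq\frac m{r^3},\qquad h\triangleq\frac{m}{\rho r^3}=\frac{\partial\log r}{\partial\log m},\qquad F\triangleq r^3(\si-3b-3q),
\]
\[
J\triangleq\int_0^m\frac{w}{r^2}dm,\qquad N\triangleq\int_0^m\frac{dm}{r^3}.
\]
The density is Lipschitz and vanishes at the origin, so $N$ is finite. The functions $\si,b,q,F,J,N$ extend continuously to $m=0$. In a vacuum ball $\si$ is constant and $u$ is linear in $x$. Thus, for both kinds of vacuum set,
\begin{equation}\label{zero}
\si(0,t)=3b(0,t),\qquad q=F=J=N=0\ \text{ at }m=0 .
\end{equation}

\begin{lemma}\label{ident}
For $m>0$ and $0<t<T^*$,
\begin{gather}
F_m=r^3\si_m=rw_t,\qquad (b+q)_m=\frac{F}{\rho r^6},\qquad (b+N)_m=\frac{\si-3b}{\rho r^3},\label{i1}\\
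h_t=h(\rho-\si+3b)=q-h\left(3q+r^{-3}F\right),\label{ih}\\
J_t=\si-3b(0,t)+2\int_0^m\frac{w^2}{r^3}dm,\label{iJ}\\
\si_t=\rho(r^4\si_m)_m+(4b-\si)(\rho-\si)+6b^2,\label{iS}\\
F_t=\rho r^4F_{mm}-2r^4\si_m+r^3(4b-\si)(\rho-\si+3b).\label{iF}
\end{gather}
\end{lemma}

\begin{proof}
The identities \eqref{i1} and \eqref{ih} follow directly from \eqref{lag} and $F=r^3\si-3r^2w-3m$. Integrating $(w/r^2)_t=\si_m+2w^2/r^3$ in $m$ and using \eqref{zero} gives \eqref{iJ}. Differentiating $\si=\rho(1+(r^2w)_m)$ in time gives
\[
\si_t=\si(\si-\rho)+\rho(r^4\si_m)_m-2\rho(r^3b^2)_m .
\]
Since $\rho r^3b_m=\si-\rho-3b$, we have $2\rho(r^3b^2)_m=4b(\si-\rho)-6b^2$, which proves \eqref{iS}. Finally,
\[
F_t=r^3\si_t-3r^3b\si+6r^3b^2-3r^4\si_m,\qquad \rho r^3(r^4\si_m)_m=\rho r^4F_{mm}+r^4\si_m ,
\]
and \eqref{iF} follows from \eqref{iS}.
\end{proof}

Identity \eqref{iJ} is the radial form of the representation of Kazhikhov--Shelukhin \cite{KS}. Maximum principles for the one-dimensional analogue of \eqref{iS} have been used to prove global existence; see \cite{CDNP}.

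\section{A priori estimates (I): Maximum principles}

In this section and the next, $(\rho,u)$ is the solution with data as in Theorem \ref{th}, and $0<T<T^*$. Let $a(t)$ be the smallest positive radius at which $m=r^2$, and put
\[
M(t)\triangleq a(t)^2 .
\]
This radius exists because $m/r^2$ tends to $0$ as $r\to0$ and to $\infty$ as $r\to\infty$.

Five absolute constants are fixed in the following order.
\begin{itemize}
\item $L\ge4$ is large, and is fixed in Lemma \ref{lF}.
\item $\eta$ is small, and is fixed in Lemma \ref{gain}.
\item $\de\le1/100$ satisfies $(3L)^{2\de}\le1.1$ and $\eta^{6\de}\ge0.9$.
\item $v_0$ is large in terms of $L$, $\eta$ and $\de$.
\item $K\triangleq v_0/\eta^3$.
\end{itemize}

The key a priori estimate is the following.

\begin{pro}\label{pr}
Suppose that, for all $t\in[0,T]$,
\begin{equation}\label{boot}
\begin{cases}
h\le2\de,\quad b\ge10q&\text{for }0<m\le3LM,\\
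w\ge v_0/2&\text{for }M\le m\le3LM,\\
b\ge\frac12b(0,t)>0&\text{for }0\le m\le2M.
\end{cases}
\end{equation}
Then, for all $t\in[0,T]$,
\begin{equation}\label{better}
\begin{cases}
h\le\de,\quad b\ge20q&\text{for }0<m\le3LM,\\
w\ge 3v_0/4&\text{for }M\le m\le3LM,\\
b\ge\frac34b(0,t),\quad b(0,t)\ge K/r_0&\text{for }0\le m\le2M.
\end{cases}
\end{equation}
\end{pro}

The proof ends with Lemma \ref{close}. Until then we assume \eqref{boot}. In this section $C$ denotes constants that do not depend on $L,\eta,\de,v_0$.

We first record some direct consequences of \eqref{boot}. Since $\partial\log(m/r^2)/\partial\log m=1-2h>0$, the root $a(t)$ is simple and is $C^1$ in $t$. Differentiating $r(a^2,t)=a$ gives
\begin{equation}\label{adot}
-a'=\frac{w(M,t)}{1-2h(M,t)}\ge\frac{v_0}2 .
\end{equation}
The bound on $h$ gives
\begin{equation}\label{geo}
(m/M)^{2\de}\le r/a\le1\quad(m\le M),\qquad 1\le r/a\le1.1\quad(M\le m\le3LM).
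\end{equation}
Since $q_m=(1-3h)N_m$, we also have
\begin{equation}\label{Nb}
N\le2q\le 6L/a\quad(m\le3LM),\qquad N\ge2/a\quad(m\ge LM).
\end{equation}

At $t=0$, \eqref{in} says that $h\le1/K$, $b\ge K/r_0$ and $\si_m\ge0$ for $r\le r_0$. The mass at $r_0$ is $Kr_0^2>3LM(0)$, and $r_0/a(0)\le(Kr_0^2/a(0)^2)^{1/K}$. Using \eqref{i1} we conclude that
\begin{equation}\label{init}
r_0\le2a(0),\qquad h\le\frac1K,\quad b\ge\frac K{r_0},\quad F\ge0\qquad\text{for }t=0,\ m\le3LM(0).
\end{equation}
Condition \eqref{out} says that $\si>0$ and $J\ge0$ everywhere at $t=0$.

We begin with three estimates that hold in the whole space.

\begin{lemma}\label{lJ}
For all $m>0$ and $t\le T$, we have $J\ge0$ and $N_t\ge0$.
\end{lemma}

\begin{proof}
By \eqref{boot} and \eqref{geo},
\[
2\int_M^{2M}\frac{w^2}{r^3}dm=2\int_M^{2M}\frac{bw}{r^2}dm\ge\frac{v_0}{3}b(0,t)>3b(0,t).
\]
So \eqref{iJ} gives $J_t>\si$ for $m\ge2M$. Choose $m_\infty>3LM(0)$ such that $\si>0$ for $m\ge m_\infty$ and $t\le T$. Then $J\ge0$ for $m\ge m_\infty$. Also $J\ge0$ for $m\le3LM$, because $w>0$ there.

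A negative minimum of $J$ would thus be attained at a point with $t>0$ and $3LM<m<m_\infty$. At that point $J_t\le0$, $w=0$ and $(r^2w)_m=r^4J_{mm}\ge0$. By \eqref{lag}, $\si\ge\rho>0$, which contradicts $J_t>\si$. Hence $J\ge0$.

Since $J/r^2\to0$ as $m\to0$, integration by parts gives
\[
N_t=3\int_0^m\frac{J_m}{r^2}dm=\frac{3J}{r^2}+6\int_0^m\frac{Jr_m}{r^3}dm\ge0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lB}
For all $m\ge0$ and $t\le T$, we have $b+N>0$.
\end{lemma}

\begin{proof}
At $t=0$ we have $(r^2w+m)_m=\si/\rho>0$, and therefore $b>-q\ge-N$. The inequality holds for $m\le3LM$ by \eqref{boot}. It holds for large $m$, uniformly in $t$, since $b$ is bounded and $N\to\infty$.

Consider a zero of $b+N$ at the first time when one appears. It is a minimum in $m$, so \eqref{i1} gives $\si=3b$ and $\si_m\ge3b_m=-3/r^3$. By Lemma \ref{lJ} and \eqref{Nb}, at this point
\[
0\ge(b+N)_t=b^2+r\si_m+N_t\ge N^2-\frac3{r^2}>0,
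\]
which is impossible.
\end{proof}

\begin{lemma}\label{lS}
For $t\le T$,
\begin{equation}\label{sig}
\si>0\quad(0\le m\le2LM),\qquad \si\ge-24L/a\quad(m\le3LM).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,2]$ and $\chi=1$ on $[3,\infty)$. Put
\[
\psi=4\chi\Big(\frac m{LM}\Big)N .
\]
By \eqref{adot} and Lemma \ref{lJ}, $\psi_t\ge0$. In view of \eqref{Nb}, it suffices to show that $\si+\psi>0$. This holds at $t=0$, at $m=0$, and for large $m$. At a first zero, \eqref{iS} gives
\begin{equation}\label{touch}
(4b+\psi)(\rho+\psi)+6b^2\le\rho(r^4\psi_m)_m .
\end{equation}

If $m\le2LM$, the right side of \eqref{touch} vanishes and the left side is positive.

If $2LM<m<3LM$, then \eqref{geo} and \eqref{Nb} give
\[
\rho(r^4\psi_m)_m=4\left(\frac{\rho r^4\chi''N}{(LM)^2}+\frac{2\rho r\chi'}{LM}+\frac{4r\chi'N}{LM}+\frac\chi{r^2}\right)\le C\left(\frac\rho a+\frac1{a^2}\right).
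\]
The left side of \eqref{touch} is at least $4b\rho+6b^2$, and $b\ge v_0/(3a)$. This is impossible for large $v_0$.

If $m\ge3LM$, the right side equals $4/r^2$. Since $b>-N$, the left side is at least
\[
16N(b+N)+6b^2\ge6N^2\ge24/a^2 .
\]
This is again impossible.
\end{proof}

We can now show that the inner gas is not decelerated.

\begin{lemma}\label{lF}
If $L$ is a sufficiently large absolute constant, then $F\ge0$ for $m\le LM$ and $t\le T$.
\end{lemma}

\begin{proof}
For $0\le z<2$ let $k(z)=(z-1)_+^3/(2-z)^2$. This function is $C^2$, and it satisfies
\[
0\le 3k\le zk',\qquad k'+|k''|\le C(1+k)^2 .
\]
On $0\le m<2LM(t)$ put
\[
E=a^3k\Big(\frac m{LM}\Big),\qquad W=F+E\si .
\]
Then $E_m=ak'/L\ge0$, $E_{mm}=k''/(L^2a)$ and $E_t=-a^2a'(2zk'-3k)\ge0$. Since $E=0$ for $m\le LM$, it suffices to prove that $W\ge0$.

We have $W\ge0$ at $t=0$ and $W=0$ at $m=0$. By \eqref{sig}, $W\to\infty$ as $m\to2LM(t)$, uniformly in $t$. So a negative minimum would be attained at a point with $t>0$ and $0<m<2LM$. At that point
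\[
W_m=0,\qquad \mathcal PW\le0,\qquad\text{where }\mathcal P\triangleq\partial_t-\rho r^4\partial_m^2 .
\]
Since $W<0$ and $\si>0$, we have $F<0$ there. Together with \eqref{boot}, this gives
\[
(r^3+E)\si<3r^3(b+q)\le3.3\,r^3b,\qquad 4b-\si\ge0.7\,b,\qquad \rho-\si+3b\ge(1-3h)\rho\ge0.9\rho .
\]
The condition $W_m=0$ means that $\si_m=-E_m\si/(r^3+E)\le0$. Now we use \eqref{iS}, \eqref{iF} and the inequality $6b^2-\si(4b-\si)\ge2b^2$. Dropping the nonnegative terms $-2r^4\si_m$, $\si E_t$ and $-2\rho r^4E_m\si_m$, we obtain
\begin{equation}\label{PW}
\mathcal PW\ge\tfrac12\rho b(r^3+E)-\rho r^4E_{mm}\si+E\left(2b^2+4r\si_m\right).
\end{equation}
If $m\le LM$, the right side is positive. If $m>LM$, then $a\le r\le1.1a$, and hence
\[
\si\le\frac{Cb}{1+k},\qquad r^4|E_{mm}|\si\le\frac C{L^2}b(r^3+E),\qquad r|\si_m|\le\frac{Cb}{La}\le\frac{Cb^2}{L}.
\]
So the right side of \eqref{PW} is positive once $L$ is large. This contradicts $\mathcal PW\le0$.
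\end{proof}

\section{A priori estimates (II): Thickness and speed of the front}

In this section $C$ may depend on $L$, but not on $\eta$, $\de$ or $v_0$. The mean radius and mean inward speed of the innermost mass $m$ are
\[
X(m,t)\triangleq\frac1m\int_0^mr\,dm,\qquad U(m,t)\triangleq\frac1m\int_0^mw\,dm=-X_t .
\]
The function $X$ is increasing in $m$, and
\begin{equation}\label{rX}
0\le r-X=\frac1m\int_0^mrh\,dm\le r\sup_{(0,m]}h .
\end{equation}

\begin{lemma}\label{mono}
Let $0<m'\le m\le LM(t)$ and $t\le T$. Then $b+q$ is nondecreasing in $m$, and
\begin{equation}\label{Ut}
U_t\ge\frac F{mr}\ge0,
\end{equation}
\begin{equation}\label{wU}
(b+q)(m,t)\ge\frac{U(m',t)}{X(m',t)},\qquad w(m,t)\ge U(m',t)-\frac m{r^2}.
\end{equation}
If $-a'\ge v/2$ on $[t_*,t]$ for some $v>0$, then
\begin{equation}\label{thin}
h(m,t)\le h(m,t_*)+\frac{2L}v\Big(\frac m{M(t)}\Big)^{5/6}.
\end{equation}
\end{lemma}

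\begin{proof}
Lemma \ref{lF} and \eqref{i1} show that $b+q$ is nondecreasing, and that
\[
mU_t=\int_0^m\frac{F_m}rdm=\frac Fr+\int_0^m\frac{Fr_m}{r^2}dm\ge\frac Fr .
\]
On $(0,m')$ we have $w\le r\,(b+q)(m,t)$. Averaging over $(0,m')$ gives the first inequality in \eqref{wU}. The second follows because $r(m,t)\ge X(m',t)$.

Since $M$ decreases, $m\le LM(s)$ for all $s\le t$. By \eqref{ih} and \eqref{geo},
\[
h_t\le q\le \frac La\Big(\frac mM\Big)^{5/6}=Lm^{5/6}a^{-8/3}.
\]
Integrating in time with $dt\le2|da|/v$ proves \eqref{thin}.
\end{proof}

Define times $t_j$, as long as they lie in $[0,T]$, and masses $m_j$ by
\[
a(t_j)=(\eta/2)^ja(0),\qquad m_j=\eta^3M(t_j).
\]
Then $m_j\le4\eta M(t)\le M(t)$ for $t_j\le t\le t_{j+1}$. The next lemma gives the gain of speed from one scale to the next.

\begin{lemma}\label{gain}
If $\eta$ is sufficiently small, the following holds for every $v\ge v_0$. Suppose that $t_{j+1}\le T$, that $U(m_j,t_j)\ge v$, and that
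\begin{equation}\label{hyp}
h\le\frac1v\left(\eta^3+2L\Big(\frac mM\Big)^{5/6}\right)\qquad\text{for }m\le m_j,\quad t_j\le t\le t_{j+1}.
\end{equation}
Then $U(m_{j+1},t_{j+1})\ge v+\eta/64$.
\end{lemma}

\begin{proof}
The scaling $(r,t,m,\rho)\mapsto(r/\ell,\,t/\ell,\,m/\ell^2,\,\ell\rho)$ preserves \eqref{lag}, $w$ and $h$. So we may assume that $a(t_j)=1$. Write
\[
\mo=m_j=\eta^3,\qquad \ml=m_{j+1}=\eta^5/4,\qquad \overline X(t)=X(\mo,t).
\]
Suppose that the conclusion fails. By \eqref{Ut},
\begin{equation}\label{contra}
U(\mo,t)\ge v,\qquad U(\ml,t)\le v+\eta/64\qquad\text{on }[t_j,t_{j+1}].
\end{equation}
From \eqref{geo} and \eqref{rX} we have $\overline X(t_j)\ge3/4$ and $\overline X(t_{j+1})\le\eta/2$. Hence there are times $s_0<s_1<s_2<s_3$ in $(t_j,t_{j+1})$ at which $\overline X$ equals $1/2$, $4\eta$, $2\eta$ and $\eta$, respectively.

Put $y=h/m=(\log r)_m$. On $[t_j,t_{j+1}]$, \eqref{hyp} gives
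\begin{equation}\label{small}
\int_{\ml}^{\mo}y\,dm\le\frac Cv,\qquad \sup_{m\le\ml}h+\int_{\ml}^{\mo}y(m,t_j)\,dm\le\frac{C\eta^{5/2}}v .
\end{equation}
Together with \eqref{rX} and \eqref{hyp}, this shows that
\begin{equation}\label{same}
r(m,t),\ X(m,t)=\left(1+O(v^{-1})\right)\overline X(t)\qquad\text{for }\ml\le m\le\mo .
\end{equation}

\emph{Step 1. The speeds change by a bounded amount.} Let $\ml\le m\le\mo$. By \eqref{same}, the decrease of $X(m,\cdot)$ over $[t_j,s_0]$ agrees with that of $X(\mo,\cdot)$ up to a factor $1+O(v^{-1})$. Likewise, its decrease over $[s_2,s_3]$ agrees with that of $X(\ml,\cdot)$ up to such a factor. Since $U(m,\cdot)$ is nondecreasing, \eqref{contra} gives
\begin{equation}\label{speeds}
v-C\le U(m,s_0)\le U(m,s_2)\le v+C .
\end{equation}
In particular, $v\le-\overline X{}'\le v+C$ on $[t_j,s_2]$. On this interval $r\ge\eta$, so \eqref{Ut}, \eqref{same} and \eqref{speeds} give
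\begin{equation}\label{Fsmall}
\int_{s_0}^{s_2}\Big(3q+\frac F{r^3}\Big)dt\le\frac{C\eta}v+\frac{m}{\eta^2}\int_{s_0}^{s_2}U_t\,dt\le C\eta .
\end{equation}

\emph{Step 2. The layer expands.} By \eqref{ih}, $y_t=r^{-3}-y(3q+r^{-3}F)$. We integrate this equation using \eqref{same}, \eqref{Fsmall}, $F\ge0$ and $v^{-1}\le\eta$. For $\ml\le m\le\mo$ we obtain
\begin{equation}\label{y}
y(m,s_2)\ge\frac{1-C\eta}{8\eta^2v},\qquad y(m,s_1)\le y(m,t_j)+\frac{1+C\eta}{32\eta^2v}.
\end{equation}
Consider the distance $d(t)=X(\mo,t)-X(\ml,t)$. Since $r_m=ry$,
\[
d=\frac1{\mo}\int_{\ml}^{\mo}\big(r-X(\ml,t)\big)dm=\int_{\ml}^{\mo}\Big(1-\frac m{\mo}\Big)ry\,dm+\Big(1-\frac{\ml}{\mo}\Big)(r-X)(\ml,t).
\]
Here $\int_{\ml}^{\mo}(1-m/\mo)\,dm=\frac12\eta^3(1+O(\eta^2))$. By \eqref{rX} and \eqref{small}, the last term lies between $0$ and $C\overline X\eta^{5/2}/v$. So \eqref{small}, \eqref{same} and \eqref{y} yield
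\[
v\,d(s_2)\ge\frac{\eta^2}8-C\eta^3,\qquad v\,d(s_1)\le\frac{\eta^2}{16}+C\eta^3 .
\]
On the other hand, \eqref{contra} gives $d'=U(\ml,t)-U(\mo,t)\le\eta/64$ and $s_2-s_1\le2\eta/v$. Therefore
\[
\frac{\eta^2}{16}-C\eta^3\le v\big(d(s_2)-d(s_1)\big)\le\frac{\eta^2}{32}.
\]
This is false for small $\eta$.
\end{proof}

The following lemma completes the proof of Proposition \ref{pr}.

\begin{lemma}\label{close}
We have $U(m_j,t_j)\ge v_0$ whenever $t_j\le T$, and \eqref{better} holds on $[0,T]$.
\end{lemma}

\begin{proof}
By \eqref{init}, $U(m_0,0)\ge KX(m_0,0)/r_0\ge3K/8\ge v_0$. Since $1/K=\eta^3/v_0$, the estimates \eqref{adot}, \eqref{init} and \eqref{thin} with $t_*=0$ give \eqref{hyp} with $v=v_0$. The first assertion now follows from Lemma \ref{gain} by induction.

Fix $t\le T$, and let $t_j$ be the last of these times with $t_j\le t$. By \eqref{Ut}, \eqref{wU} with $m'=m_j$, and \eqref{thin},
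\begin{equation}\label{mid}
w\ge v_0-L\quad(M\le m\le LM),\qquad h\le C/v_0\quad(m\le LM).
\end{equation}

\emph{The outer masses $LM<m\le3LM$.} Let $s<t$ be the time at which $m=LM(s)$, or let $s=0$ if there is no such time. Then $a(s)\le\sqrt3a(t)$, $t-s\le4a(t)/v_0$ and $h(m,s)\le C/v_0$. By \eqref{lag} and \eqref{sig}, on $[s,t]$,
\[
\Big(\frac1\rho\Big)_t=1-\frac\si\rho\le1+\frac{24L}{a(t)\rho}.
\]
Gronwall's inequality and \eqref{geo} give $h(m,t)\le C/v_0$. Hence $h\le\de$ for all $m\le3LM$.

On the same range of masses,
\[
(r^2w)_m\ge-1-\frac{24Lhr^3}{am}\ge-2 .
\]
With \eqref{mid}, this gives $w\ge(v_0-5L)/1.21\ge3v_0/4$ for all $M\le m\le3LM$. Since $q\le3L/a$, we also have $b\ge20q$ there.

\emph{The inner masses $m\le M$.} Put $z=m/M(t)$ and $A=4a(t)z^{-1/2}$. We claim that
\begin{equation}\label{core}
U(m,t)\ge\tfrac14v_0z^{4\de}.
\end{equation}
If $A\le a(0)$, choose $s<t$ with $a(s)=A$. Then $m/M(s)=z^2/16$, so \eqref{geo} and \eqref{rX} give
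\[
X(m,s)\ge\tfrac34Az^{4\de}\ge3a(t)\ge3X(m,t).
\]
Since $t-s\le2A/v_0$ and $U$ is nondecreasing in time,
\[
U(m,t)\ge\frac{X(m,s)-X(m,t)}{t-s}\ge\tfrac14v_0z^{4\de}.
\]
If $A>a(0)$, then $m/M(0)\ge z^2/16$, and hence $X(m,0)\ge\frac34a(0)z^{4\de}$. By \eqref{init}, $U(m,t)\ge U(m,0)\ge\frac38Kz^{4\de}$. This proves \eqref{core}.

By \eqref{geo}, $m/r^2\le z^{1-4\de}\le z^{4\de}$. So \eqref{wU} and \eqref{core} give $w\ge(v_0/4-1)m/r^2$, and in particular $b\ge20q$.

Finally, for $m\le2M$, the monotonicity of $b+q$ gives $1.05\,b\ge b+q\ge b(0,t)$. Since $U$ increases and $X$ decreases in time, \eqref{wU} and \eqref{init} give $b+q\ge K/r_0$. Letting $m\to0$ we obtain $b(0,t)\ge K/r_0$.
\end{proof}

\section{Proofs of Theorem \ref{th} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{th}]
\emph{Step 1. The life span.} By \eqref{init} and \eqref{i1}, the inequalities \eqref{better} hold at $t=0$. If they hold at some time, then \eqref{boot} holds for a short time afterwards. Indeed, the root $a(t)$ is simple, the functions $b,q,w$ are continuous up to $m=0$, and $b$ has a positive lower bound on $m\le3LM$. Moreover, $h$ is continuous for $m>0$, and $(\log h)_t$ is bounded by \eqref{ih}. Proposition \ref{pr} and a continuity argument therefore show that \eqref{better}, and all the lemmas of Sections 3 and 4, hold on $[0,T^*)$.

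Given $t<T^*$, take $m=M(t)$. By \eqref{Ut}, $X(m,\cdot)$ is concave on $[0,t]$. Hence, by \eqref{init},
\[
0<X(m,t)\le X(m,0)-tU(m,0)\le\Big(1-\frac{Kt}{r_0}\Big)X(m,0).
\]
This proves \eqref{life}.

\emph{Step 2. The density.} From now on $C$ may depend on the data. The monotonicity of $b+q$, \eqref{geo} and \eqref{energy} give, for $m\le M$,
\begin{equation}\label{bup}
0<b\le\frac1M\int_M^{2M}(b+q)\,dm\le\frac C{a^2}.
\end{equation}

Suppose that $a(t)$ has a positive limit as $t\to T^*$. Then $b$ is bounded for $m\le M$, and \eqref{geo} and \eqref{energy} yield
\[
|J|\le C\int_0^M\frac{dm}r+\Big(\int_a^\infty\rho w^2r^2dr\Big)^{1/2}\Big(\int_a^\infty\frac\rho{r^2}dr\Big)^{1/2}\le C .
\]
By \eqref{lag} and \eqref{iJ}, $(\log\rho)_t\le\si\le J_t+3b(0,t)$, so $\rho$ is bounded up to $T^*$. For radial fields $|u|\le Cr^{-1/2}\|\na u\|_{L^2}$. Using this for $r\ge a$ and \eqref{bup} for $r\le a$, we get $u\in L^2(0,T^*;L^\infty)$. This contradicts Lemma \ref{crit}.

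Thus $a(t)\to0$. By \eqref{adot} and \eqref{bup}, $-a'\le C/a$, and so $a(t)^2\le C(T^*-t)$. On the sphere $r=a(t)$ we have $m=a^2>0$ and $\rho=1/(ha)\ge1/a$. This proves \eqref{blow} and the assertion on the vacuum set.

\emph{Step 3. The velocity.} Since $a(t)\to0$, all the times $t_j$ are defined, and $t_j\to T^*$. By \eqref{Ut} and \eqref{wU},
\begin{equation}\label{last}
w(M,t)\ge U(m_j,t_j)-1\qquad\text{for }t_j\le t\le t_{j+1}.
\end{equation}
Assume \eqref{edge}, that is, $h(m,0)\to0$ as $m\to0$. It suffices to show that
\[
v_\infty\triangleq\liminf_{j\to\infty}U(m_j,t_j)
\]
is infinite. If it is finite, put $v=\max\{v_0,\,v_\infty-\eta/128\}$. Then there is an index $i$ such that $U(m_j,t_j)\ge v$ for all $j\ge i$. By \eqref{last} and \eqref{adot}, $-a'\ge v/2$ on $[t_i,T^*)$.

Estimate \eqref{thin} with $t_*=0$ and the speed $v_0$ shows that $h(m,t_i)\to0$ as $m\to0$. Applying \eqref{thin} again, with $t_*=t_i$ and the speed $v$, we see that \eqref{hyp} holds for all large $j$. Lemma \ref{gain} then gives
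\[
v_\infty\ge v+\eta/64\ge v_\infty+\eta/128,
\]
a contradiction. Theorem \ref{th} is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use one of two profiles $\varrho$. In each case $r_1$ denotes the smallest positive root of $\int_0^r\varrho s^2ds=Kr^2$.
\begin{itemize}
\item For a vacuum point, take $\varrho(r)=r^{2n}$ with an integer $n$ such that $2n+3>K$.
\item For a vacuum ball, take a smooth nondecreasing $\varrho$ that vanishes exactly on $[0,1]$. Multiply it by a constant so large that $r_1\le1+1/(2K)$. Note that $\int_0^r\varrho s^2ds\le(r-1)r^2\varrho(r)$ for $r\ge1$.
\end{itemize}
In both cases there is a number $K'>K$ such that $r^3\varrho\ge K'\int_0^r\varrho s^2ds$ on a neighborhood of $[0,r_1]$. In the second case \eqref{edge} holds as well.

Put
\[
\Sigma(r)=\varrho(3r_1)+\frac{6K}{r_1}+\int_0^rs\varrho(s)\,ds .
\]
Let $0\le\chi\le1$ be a smooth cutoff that equals $1$ for $r\le2r_1$ and $0$ for $r\ge3r_1$. For small $\ell>0$ define
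\[
\rho_0=\Big(\frac{\chi\varrho}\ell+(1-\chi)\tilde\rho\Big)\Big(\frac r\ell\Big),\qquad 
\si_0=\Big(\frac{\chi\Sigma}\ell+(1-\chi)\tilde\rho\Big)\Big(\frac r\ell\Big),\qquad 
w_0=\frac1{r^2}\int_0^r(\si_0-\rho_0)s^2ds .
\]
The field $u_0=-w_0x/r$ is smooth, is a multiple of $x/|x|^3$ for large $|x|$, and satisfies $\rho_0-\div u_0=\si_0$. So \eqref{reg} and \eqref{comp} hold with $g=\na\si_0/\rho_0\in C_c^\infty$, where $g=x/\ell^2$ for $r\le2\ell r_1$.

We have $r_0=\ell r_1$, $\inf\si_0>0$ and $w_0\ge0$. Moreover, $w_0/r\ge2K/r_0$ for $r\le2r_0$. Hence \eqref{in} and \eqref{out} hold. As $\ell\to0$, the energy is $O(\ell^2|\log\ell|)$ and $\|u_0\|_{H^1}^2=O(\ell)$. We fix $\ell$ so small that the required bound holds.

Now perturb $(\rho_0,g)$ as in the statement. The velocity is recovered from
\[
\si_0=\tilde\rho-\int_r^\infty\rho_0\,g\cdot\frac x{|x|}\,ds
\]
and the formula for $w_0$. A perturbation of size $\epsilon$ in $C^1$ changes $\si_0$ and $g\cdot x/|x|^2$ by $O(\epsilon)$, and $w_0$ by $O(\epsilon\min\{r,r^{-2}\})$. It multiplies $r^3\rho_0/\mathcal M$ by $1+O(\epsilon)$, and it moves the simple root $r_0$ by $O(\epsilon)$. So \eqref{in} and the first condition in \eqref{out} persist for small $\epsilon$, and so does \eqref{edge} in the case of a ball. Finally, $\int_0^r\rho_0w_0\,ds$ remains nonnegative for $r\le r_0$ because $w_0\ge0$ there. For $r\ge r_0$ it has a positive lower bound before the perturbation and changes by $O(\epsilon)$. Thus the second condition in \eqref{out} persists too, and Theorem \ref{th} applies.
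\end{proof}

\begin{thebibliography}{99}

\bibitem{B} A. Biasi, Self-similar solutions to the compressible Euler equations and their instabilities, {\it Commun. Nonlinear Sci. Numer. Simul.} {\bf 103} (2021), 106014.

\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids, arXiv:2208.09445.

\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani, Non-radial implosion for compressible Euler and Navier--Stokes in $\mathbb T^3$ and $\R^3$, arXiv:2310.05325.

\bibitem{CK} Y. Cho, H. Kim, On classical solutions of the compressible Navier--Stokes equations with nonnegative initial densities, {\it Manuscripta Math.} {\bf 120} (2006), 91--129.

\bibitem{CDNP} P. Constantin, T. D. Drivas, H. Q. Nguyen, F. Pasqualotto, Compressible fluids and active potentials, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 37} (2020), 145--180.

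\bibitem{FNP} E. Feireisl, A. Novotn\'y, H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, {\it J. Math. Fluid Mech.} {\bf 3} (2001), 358--392.

\bibitem{GH} Y. Gu, X. D. Huang, Implosion for the three-dimensional full compressible Navier--Stokes equations, arXiv:2612.07259.

\bibitem{H92} D. Hoff, Spherically symmetric solutions of the Navier--Stokes equations for compressible, isothermal flow with large, discontinuous initial data, {\it Indiana Univ. Math. J.} {\bf 41} (1992), 1225--1302.

\bibitem{H95} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, {\it J. Differential Equations} {\bf 120} (1995), 215--254.

\bibitem{H97} D. Hoff, Discontinuous solutions of the Navier--Stokes equations for multidimensional flows of heat-conducting fluids, {\it Arch. Rational Mech. Anal.} {\bf 139} (1997), 303--354.

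\bibitem{HL} X. D. Huang, J. Li, Global classical and weak solutions to the three-dimensional full compressible Navier--Stokes system with vacuum and large oscillations, {\it Arch. Ration. Mech. Anal.} {\bf 227} (2018), 995--1059.

\bibitem{HLXs} X. D. Huang, J. Li, Z. P. Xin, Serrin-type criterion for the three-dimensional viscous compressible flows, {\it SIAM J. Math. Anal.} {\bf 43} (2011), 1872--1886.

\bibitem{HLX} X. D. Huang, J. Li, Z. P. Xin, Global well-posedness of classical solutions with large oscillations and vacuum to the three-dimensional isentropic compressible Navier--Stokes equations, {\it Comm. Pure Appl. Math.} {\bf 65} (2012), 549--585.

\bibitem{Hu} C. Hunter, On the collapse of an empty cavity in water, {\it J. Fluid Mech.} {\bf 8} (1960), 241--263.

\bibitem{JZ} S. Jiang, P. Zhang, On spherically symmetric solutions of the compressible isentropic Navier--Stokes equations, {\it Comm. Math. Phys.} {\bf 215} (2001), 559--581.

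\bibitem{KS} A. V. Kazhikhov, V. V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, {\it J. Appl. Math. Mech.} {\bf 41} (1977), 273--282.

\bibitem{LWX} H.-L. Li, Y. Wang, Z. P. Xin, Non-existence of classical solutions with finite energy to the Cauchy problem of the compressible Navier--Stokes equations, {\it Arch. Ration. Mech. Anal.} {\bf 232} (2019), 557--590.

\bibitem{L} P.-L. Lions, {\it Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}, Oxford University Press, New York, 1998.

\bibitem{MN} A. Matsumura, T. Nishida, The initial value problem for the equations of motion of viscous and heat-conductive gases, {\it J. Math. Kyoto Univ.} {\bf 20} (1980), 67--104.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, II, {\it Ann. of Math. (2)} {\bf 196} (2022), 567--778, 779--889.

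\bibitem{R} Lord Rayleigh, On the pressure developed in a liquid during the collapse of a spherical cavity, {\it Philos. Mag.} {\bf 34} (1917), 94--98.

\bibitem{SWWZ} F. Shao, S. Wang, D. Wei, Z. Zhang, Blow-up of the 3-D compressible Navier--Stokes equations for monatomic gases, arXiv:2501.15701.

\bibitem{X} Z. P. Xin, Blowup of smooth solutions to the compressible Navier--Stokes equation with compact density, {\it Comm. Pure Appl. Math.} {\bf 51} (1998), 229--240.

\bibitem{XY} Z. P. Xin, W. Yan, On blowup of classical solutions to the compressible Navier--Stokes equations, {\it Comm. Math. Phys.} {\bf 321} (2013), 529--541.

\end{thebibliography}
\end{document}
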